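\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\frM}{\mathfrak M}
\newcommand{\frT}{\mathfrak T}
\newcommand{\bd}{\mathbf d}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spt}{spt}
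\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[Generic regularity at strict singularities]{Generic regularity for minimizing hypersurfaces at strict singularities in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, an area-minimizing hypersurface for a generic smooth metric has no singular point at which the blow-up limits are strictly minimizing and the tangent cone is unique up to rotation. The tangent cone may have a singular link and a spine of any dimension, and it need not be integrable. As a consequence, generic regularity in any given dimension follows from two statements about minimizers in Euclidean space. We do not prove those two statements.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(N^{n+1},g)$ be a closed oriented Riemannian manifold. A hypersurface of least area, in a homology class or with a given boundary, is smooth in its interior away from a closed set of dimension at most $n-7$; see \cite{SimGMT}. The generic regularity conjecture (cf.\ \cite[Problem 108]{Yau}) predicts that this set is empty for a generic metric.

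The conjecture was proved for $n+1=8$ by Hardt--Simon and Smale \cite{HS,Sma}, for $n+1=9,10$ by Chodosh--Mantoulidis--Schulze \cite{CMS1}, and for $n+1=11$ by Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW}. In higher dimensions the generic singular set has dimension at most $n-10-\epsilon_n$ by \cite{CMSW}, which improves on \cite{CMS2}. For the failure of generic regularity in higher codimension, see \cite{Liu1}.

These proofs eliminate a singularity only if the spine of its tangent cone has small dimension. Here we give a mechanism that does not depend on any dimension. We show that a generic minimizer has no singular point satisfying two conditions: the blow-up limits near the point are strictly minimizing, and the tangent cone is unique up to rotation. See Theorem \ref{thm:main}. This falls short of the conjecture, since we cannot exclude singular points where one of the conditions fails; see Remark \ref{rem:short}.

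\subsection{Non-technical overview of new ideas}
The arguments of \cite{CMS1,CMS2,CMSW} push the minimizer to one side. Near a singular point modeled on $\cC_\circ\times\RR^k$, this excites the positive Jacobi field $\varphi$ of $\cC_\circ$, which is homogeneous of some degree $-\alpha$. A ball of radius $r$ then meets the singular set only during a parameter interval of length about $r^{1+\alpha}$. There can be $r^{-k}$ such balls, so one needs $k<1+\alpha$, or a finer analysis in a borderline case. This resembles Sard's theorem for a $C^{1+\alpha}$ function of $k$ variables, which is false for large $k$ by Whitney's example.

We imitate instead the proof that a generic function is Morse, and add linear functions. If $y_1,\dots,y_k$ are coordinates on the spine, then $y_1\varphi,\dots,y_k\varphi$ are Jacobi fields. Their degree $1-\alpha$ is negative, because $\alpha>1$ for every nonflat minimizing hypercone. Thus each direction of the spine loses one translation Jacobi field and gains one field of negative degree. The cone always has at least $n+2$ Jacobi fields of degree $\le0$. A singular point that is to survive a perturbation must cancel all of them, and it has only $n+1$ coordinates with which to do so.

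For cones with smooth link, this count goes back to Simons \cite{Simons}. It underlies the Sard--Smale theorems for isolated singularities of Li--Wang \cite{LW} and Carlotto--Li--Wang \cite{CLW}, which follow White \cite{Whi}; see also \cite{Wan}. Those are the results closest to ours in method. In our setting the singular set is arbitrary and may change completely under perturbation, so there is no Fredholm theory. We replace it by a H\"older estimate for pairs of singular minimizers.

\subsection{The main theorems}
Let $E\subset\RR^{n+1}$ minimize perimeter and put $\Sigma=\partial E$. Write $d(x)=\dist(x,\Sigma)$. Let $\rho(x)$ be the regularity scale, that is, the supremum of the $r$ for which $\Sigma\cap B_r(x)$ is empty or is smooth with $|A|\le1/r$.

\begin{Def}\label{def:strict}
For $c>0$, the set $E$ is \textbf{$c$-strict} if
\begin{equation}\label{eq:strict}
P(F;B_R)-P(E;B_R)\ \ge\ c\int_{E\sd F}\frac{d}{\rho^2}\qquad\text{whenever }E\sd F\Subset B_R .
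\end{equation}
If $\Sigma$ is empty or a hyperplane, the right side is taken to be zero.
\end{Def}

For a cone with an isolated singularity, $\rho$ is comparable to $|x|$. Niu \cite{Niu}, building on De Philippis--Maggi \cite{DPM}, showed that \eqref{eq:strict} is then equivalent to the cone being strictly stable and strictly minimizing.

Fix an integral $n$-current $T_0$ in $N$, with or without boundary. Let $\cT$ be the class of currents $T_0+\partial S$ with $S$ integral. Suppose $T$ minimizes mass in $\cT$ for some smooth metric, and $p\in\spt T\setminus\spt\partial T$. By the decomposition theorem \cite[\S27]{SimGMT} and the strong maximum principle \cite{Sim87}, near $p$ we have $T=m\,\partial[\![E]\!]$ for an integer $m\ge1$ and a perimeter minimizer $E$.

\begin{Def}
A \textbf{singularity model} of $T$ at $p$ is an $L^1_{\rm loc}$ limit of rescalings of $E$ about points $y_i\to p$ by scales $r_i\to0$. A singular point $p$ is \textbf{strict} if there is $c>0$ such that every singularity model at $p$ is $c$-strict.
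\end{Def}

\begin{Thm}\label{thm:main}
Let $n+1\ge8$. There is a residual set of positive functions $w\in C^\infty(N)$ with the following property. If $T$ minimizes mass in $\cT$ for the metric $w^{2/n}g$, then $T$ has no strict interior singular point whose tangent cone is unique up to rotation.
\end{Thm}

Such metrics are $C^\infty$-dense. By a countable intersection, one residual set serves for all homology classes. Nothing is assumed about the size or shape of the singular set, or about the other singular points of $T$.

The first consequence concerns minimizers that look like thin necks around a spine, as in the construction of fractal singular sets by Simon \cite{Sim23} (see also \cite{Liu2}). We prove in Appendix \ref{app:leaves} that the relevant models are strict.

\begin{Cor}\label{cor:necks}
Let $w$ and $T$ be as in Theorem \ref{thm:main}, and let $k\ge0$. Let $\cC_\circ\subset\RR^{n+1-k}$ be a regular, strictly stable, strictly minimizing hypercone. Then $T$ has no interior singular point at which the boundary of every singularity model is empty, flat, or congruent to $S\times\RR^k$, where $S$ is $\cC_\circ$ or one of its Hardt--Simon leaves.
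\end{Cor}

The second consequence reduces generic regularity to Euclidean questions.

\begin{Cor}\label{cor:reduction}
Fix $n$ and $\Theta>1$. Assume that:
\begin{enumerate}
\item for some $c>0$, every perimeter minimizer in $\RR^{n+1}$ with density at most $\Theta$ at infinity is $c$-strict;
\item up to rotation, $\RR^{n+1}$ contains only countably many minimizing hypercones of density at most $\Theta$.
\end{enumerate}
Then for $w$ and $T$ as in Theorem \ref{thm:main}, every interior point at which $\spt T$ has density at most $\Theta$ is regular.
\end{Cor}

\subsection{The technical ingredient}
A strict cone $\cC$ has a discrete set $\Gamma(\cC)$ of degrees of homogeneous Jacobi fields with locally finite energy (Lemma \ref{lem:spectral}). Uniqueness of the tangent cone is used only to find a number that all of these sets avoid.

\begin{Thm}\label{thm:tech}
There is a residual set of positive $w\in C^\infty(N)$ with the following property. If $T$ minimizes mass in $\cT$ for $w^{2/n}g$ and $p$ is a strict interior singular point of $T$, then
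\[
\Big(0,\frac1{n+2}\Big)\ \subset\ \bigcup\big\{\Gamma(\cC):\cC\text{ is a tangent cone of $T$ at $p$}\big\}.
\]
\end{Thm}

Thus a strict singularity of a generic minimizer must have uncountably many tangent cones, with varying Jacobi spectra.

\begin{Rem}\label{rem:short}
We do not know whether the hypotheses of Corollary \ref{cor:reduction} hold for large $\Theta$. So we obtain no new dimension in which generic smoothness is unconditional. Compared with \cite[Remarks 1.7 and 1.8]{CMSW}, we remove the restriction on the dimension, the smoothness of the link of $\cC_\circ$, and integrability. On the other hand, we require strictness of all singularity models and not just of the cone. We also perturb the metric, and not the boundary.
\end{Rem}

\subsection{Strategy of proof}
Let $\beta\in(0,\frac1{n+2})$ avoid the spectra of the tangent cones. We perturb $w$ in an $(n+2)$-dimensional family with parameter $\sigma$, supported in a small annulus around the singular point. Suppose that two members of the family have minimizers with singular points $p$ and $p'$ of the kind considered.
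\begin{enumerate}[(i)]
\item A non-concentration estimate shows that the difference of the two minimizers is modeled by a Jacobi field of finite energy (Section \ref{sec:pairs} and Appendix \ref{app:noncon}). It is in the spirit of Simon's estimate \cite{Sim94}, but it compares two singular minimizers with each other.
\item For almost every $w$, the least mass grows quadratically. This limits the effect of the rest of the minimizer, about which we know nothing (Section \ref{sec:growth}).
\item At the scale of the annulus, the difference therefore contains a Jacobi field of degree $\le0$ and size $|\sigma-\sigma'|$. By a three-annulus lemma as in \cite{Sim83} and \cite[\S4]{CMSW}, it decays no faster than $r^\beta$ until $r$ is comparable to $\dist(p,p')$.
\end{enumerate}
This gives $|\sigma-\sigma'|\le C\dist(p,p')^{1-\beta}$. Hence the bad parameters form a set of dimension at most $\frac{n+1}{1-\beta}<n+2$.

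\subsection{An explanation for cylinders over the Simons cone}
Let $\cC_\circ\subset\RR^8$ be the Simons cone, so that $n+1=k+8$ and $\varphi=|x|^{-2}$. The fields we use are $|x|^{-2}$, the $k$ fields $y_i|x|^{-2}$, and the $8$ translations. Their degrees are $-2$, $-1$ and $0$, and there are $k+9$ of them. A one-sided perturbation uses only the first. It compares the exponent $3$ with $k$, which is why $k=3$ is the borderline case treated in \cite{CMSW}. With all $k+9$ fields the comparison is between $k+9$ and $k+8$, for every $k$.

\section{Preliminaries and notation}

Distances, balls and measures in $N$ refer to the fixed metric $g$. For a continuous function $w$ put
\[
A_w(T)=\int w\,d\|T\|,\qquad P_w(E)=\int_{\partial^*E}w\,d\cH^n .
\]
If $w>0$, these are mass and perimeter for $w^{2/n}g$. A \textbf{$w$-minimizer} is a minimizer of $A_w$ in $\cT$. Tangent cones and singularity models are the same for $g$ and for $w^{2/n}g$. For a large integer $\Lambda$ let
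\[
W_\Lambda=\{w\in C^4(N):w\ge1/\Lambda,\ \|w\|_{C^4}\le\Lambda\}.
\]
Unless stated otherwise, constants depend only on $(N,g)$, $T_0$ and $\Lambda$.

For a local minimizer $E$ of $P_w$ we define $\Sigma$, $d$ and $\rho$ as before. We write $\nu$ for the outer normal and $\bar d$ for the signed distance, negative in $E$. The function $\rho$ is $1$-Lipschitz, vanishes exactly on $\sing\Sigma$, and satisfies $d\le\rho\le\dist(\cdot,\sing\Sigma)$. We set $E_{y,r}=r^{-1}\exp_y^{-1}(E)\subset\RR^{n+1}$, using any orthonormal frame. We metrize $L^1_{\rm loc}$ convergence by
\[
\bd(E,F)=\sum_{j\ge1}2^{-j}\min\{1,|(E\sd F)\cap B_j|\}.
\]

We use the following standard facts for minimizers of $P_w$ with $w\in W_\Lambda$, and for minimizers in $\RR^{n+1}$; see \cite{SimGMT,Mag}.
\begin{enumerate}[(F1)]
\item Volume and perimeter satisfy uniform density estimates. Rescalings by scales tending to $0$ subconverge to a minimizer in $\RR^{n+1}$. The perimeter measures converge. The boundaries converge locally in Hausdorff distance, and in $C^4$ near regular points of the limit. The functions $d$ and $\rho$ converge locally uniformly. A limit of singular points is singular.
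\item There is a small $\kappa>0$ such that, at small scales, $\Sigma\cap B_{10\kappa\rho(x)}(x)$ is empty or a single graph. On $\{d<3\kappa\rho\}$ the function $\bar d$ is $C^3$ and $|\nabla^2\bar d|\le C/\rho$. (This follows from (F1), since a flat limit is a single hyperplane.)
\item Locally, $|\{\rho<t\}|=O(t^4)$ and $\cH^n(\Sigma\cap\{\rho<t\})=O(t^3)$, by Cheeger--Naber \cite{CN}.
\end{enumerate}

Let $\cS_\Lambda$ be the set of $\frac1\Lambda$-strict minimizers in $\RR^{n+1}$. It is compact. Indeed, let $E_i\to E$ with $E_i\in\cS_\Lambda$, and let $E\sd F\Subset B_R$. Glue $F$ to $E_i$ along a larger sphere on which $\cH^n(E_i\sd E)\to0$. Then pass to the limit in \eqref{eq:strict} using (F1) and Fatou's lemma.

\begin{Def}\label{def:adm}
Let $0<r_0\le\delta$, with $\delta$ much smaller than $1/\Lambda$. A triple $(w,E,p)$ is \textbf{$(\delta,r_0)$-admissible} if $w\in W_\Lambda$, the set $E\subset B_{1/\Lambda}(p)$ minimizes $P_w$ in this ball, $p\in\sing\partial E$, and
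\[
\bd(E_{y,r},\cS_\Lambda)\le\delta\qquad\text{for all }y\in B_{r_0}(p),\ 0<r\le r_0 .
\]
\end{Def}

If all singularity models at $p$ lie in $\cS_\Lambda$, then by (F1) the last condition holds for any given $\delta$ once $r_0$ is small.

\section{Jacobi fields on minimizing hypercones}

Let $\cC\subset\RR^{n+1}$ be a nonflat minimizing hypercone. Integrals over $\cC$ are taken over its regular part. Write $J=\Delta_\cC+|A|^2$, $\cL=\reg\cC\cap\mathbb S^n$ and $x=r\omega$. Throughout this section we assume the Hardy inequality
\begin{equation}\label{eq:hardy}
\int_\cC|\nabla u|^2-|A|^2u^2\ \ge\ c\int_\cC\frac{u^2}{\rho^2}\qquad\text{for all }u\in C^\infty_c(\reg\cC)
\end{equation}
for some $c>0$. Strict cones satisfy it, by applying \eqref{eq:strict} to the graph of $tu$ and letting $t\to0$. The \textbf{energy} of $u$ is $\int|\nabla u|^2+\rho^{-2}u^2$. We put
\[
\|u\|_s^2=s^{-n}\int_{\cC\cap B_s}u^2 .
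\]

\subsection{Spectral decomposition}

\begin{Lem}\label{lem:spectral}
\begin{enumerate}[(i)]
\item The operator $-(\Delta_\cL+|A|^2)$, with the finite-energy functions as form domain, has discrete spectrum $-\frac{(n-2)^2}4<\mu_1\le\mu_2\le\cdots$.
\end{enumerate}
Let $\psi_j$ be orthonormal eigenfunctions. Let $\gamma_j^-<\gamma_j$ be the roots of $\gamma^2+(n-2)\gamma=\mu_j$, and put $\Gamma(\cC)=\{\gamma_j\}$.
\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item Suppose $u$ has locally finite energy in $B_R$ and $Ju=f\in C_c^\infty(\reg\cC)$. Then $u_j(r)=\int_\cL u(r\omega)\psi_j$ solves
\begin{equation}\label{eq:ode}
u_j''+\tfrac{n-1}ru_j'-\tfrac{\mu_j}{r^2}u_j=\int_\cL f(r\omega)\psi_j .
\end{equation}
\item If $f=0$, then $u=\sum a_jr^{\gamma_j}\psi_j$ and
\begin{equation}\label{eq:norm}
\|u\|_s^2=\sum_jb_js^{2\gamma_j},\qquad b_j=\frac{a_j^2}{n+2\gamma_j}.
\end{equation}
\end{enumerate}
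\end{Lem}

\begin{proof}
Since $|A|\le1/\rho$, the left side of \eqref{eq:hardy} controls the whole energy. Test with $r^{-(n-2)/2}\eta(\log r)\psi(\omega)$, where $\eta$ is a cutoff on a longer and longer interval. This gives
\[
\int_\cL|\nabla\psi|^2-|A|^2\psi^2+\tfrac{(n-2)^2}4\psi^2\ \ge\ c'\int_\cL|\nabla\psi|^2+\rho^{-2}\psi^2\qquad\text{for }\psi\in C_c^\infty(\cL).
\]
Cutoffs that are functions of $\rho/t$ have gradient $O(1/\rho)$, supported where $\rho\le2t$. Hence $C_c^\infty(\cL)$ is dense in the finite-energy space. This space embeds compactly in $L^2$, because $\cL\cap\{\rho\ge t\}$ is compact and $\int_{\rho<t}\psi^2\le t^2\int\rho^{-2}\psi^2$. As $\rho\le1$ on $\cL$, this proves (i).

By the same density, we may test $Ju=f$ with $\eta(r)\psi_j(\omega)$. We may also test the equation of $\psi_j$ with $u(r\,\cdot)$ for a.e.\ $r$. This gives (ii). In (iii), the solution $r^{\gamma_j^-}$ is excluded because $\int u^2/r^2\le\int u^2/\rho^2$ is finite near the origin.
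\end{proof}

\subsection{Counting Jacobi fields}

\begin{Prop}\label{prop:count}
We have $\gamma_{n+2}\le0$.
\end{Prop}

\begin{proof}
Write $\cC=\cC_\circ\times\RR^k$, where $\cC_\circ$ is invariant under no translation. Testing \eqref{eq:hardy} with products $u(x)\eta(y/R)$ and letting $R\to\infty$ shows that $\cC_\circ$ also satisfies \eqref{eq:hardy}. Let $\varphi=r^{-\alpha}\psi_1$ be the first Jacobi field given by Lemma \ref{lem:spectral} for $\cC_\circ$. By the theorem of Zhu \cite{Zhu}, as stated in \cite[Lemma 5.3]{CMSW}, every nonflat minimizing hypercone has $\alpha>1$. Thus
\[
\varphi,\ y_1\varphi,\ \dots,\ y_k\varphi
\]
are $k+1$ independent homogeneous Jacobi fields on $\cC$ of negative degree and locally finite energy.

The fields $\langle\nu,e\rangle$ with $e\perp\{0\}\times\RR^k$ have degree $0$. They span a space of dimension $n+1-k$, since $\langle\nu,e\rangle\equiv0$ would make $\cC$ invariant along $e$. Their energy density is at most $C\rho^{-2}$, which is locally integrable by (F3). In total we have $n+2$ independent fields of degree $\le0$, and we conclude by Lemma \ref{lem:spectral}(iii).
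\end{proof}

The next lemma provides perturbations that excite all of these fields.

\begin{Lem}\label{lem:excite}
There are linearly independent $H_1,\dots,H_{n+2}\in C_c^\infty(\{1<|x|<2\}\setminus\sing\cC)$ with the following property. Write $H_\sigma=\sum\sigma_lH_l$. For every $C_1>1$ and $\beta\in(0,1)$ there are $s\in(0,\frac18)$ and $a>0$ such that, if $u$ has locally finite energy and
\[
Ju=\partial_\nu H_\sigma,\qquad|\sigma|\ge1/C_1,\qquad\int_\cC\rho^{-2}u^2\le C_1,
\]
then $\|u\|_s^2>a$ and $\|u\|_{s/2}^2>4^{-\beta}\|u\|_s^2$.
\end{Lem}

\begin{proof}
The functions $\zeta_j=r^{\gamma_j^-}\psi_j$, $j\le n+2$, are linearly independent on $\reg\cC\cap\{1<|x|<2\}$. So we can choose the $H_l$ with $\int_\cC\zeta_j\,\partial_\nu H_l=\delta_{jl}$.

Since $\int_\cC u^2/r^2<\infty$, equation \eqref{eq:ode} forces $u_j=a_jr^{\gamma_j}$ for $r<1$, and it forces $u_j$ to be a multiple of $r^{\gamma_j^-}$ for $r>2$. Multiply \eqref{eq:ode} by $r^{\gamma_j^-+n-1}$ and integrate. This gives $\sigma_j=-(\gamma_j-\gamma_j^-)a_j$ for $j\le n+2$.

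By Proposition \ref{prop:count}, in the notation of \eqref{eq:norm}, we get $\sum_{\gamma_j\le0}b_j\ge2a$ for some $a=a(\cC,C_1)>0$. Also $\sum_jb_j=\|u\|_1^2\le C_1$. So for $s<1$ we have $\|u\|_s^2\ge2a$ and
\[
\|u\|_{s/2}^2-4^{-\beta}\|u\|_s^2=\sum_jb_js^{2\gamma_j}(4^{-\gamma_j}-4^{-\beta})\ \ge\ 2a(1-4^{-\beta})-C_1s^{2\beta}.
\]
The right side is positive for small $s$.
\end{proof}

\section{Pairs of minimizers modeled by Jacobi fields}\label{sec:pairs}

A \textbf{pair} consists of an admissible triple $(w,E,p)$, a weight $w'\in W_\Lambda$, and a minimizer $E'$ of $P_{w'}$ in $B_{1/(2\Lambda)}(p)$. The functions $d$ and $\rho$ always refer to $E$. For $U\subset B_{2r_0}(p)$ put
\[
D(U)=\int_{U\cap(E\sd E')}d,\qquad I(U)=\int_{U\cap(E\sd E')}\frac d{\rho^2},
\]
\[
G(U)=\int_U\rho(x)\sup_{B_{\rho(x)/2}(x)}\Big|\nabla\log\frac{w'}w\Big|^2\,dx .
\]
Where $\partial E'$ is the graph of a small function $v$ over $\Sigma$, the first two are approximately $\frac12\int v^2$ and $\frac12\int v^2/\rho^2$. The third measures the change of weight.

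\subsection{Jacobi fields via non-concentration}

\begin{Prop}\label{prop:noncon}
There are $\delta_0,C>0$ such that every $(\delta_0,r_0)$-admissible triple has the following properties.
\begin{enumerate}[(i)]
\item Every tangent cone of $E$ at $p$ satisfies \eqref{eq:hardy}.
\item Consider a pair, a ball $B_R(y)\subset B_{r_0}(p)$, and a number $\cE\ge0$ such that $P_w(E')\le P_w(F)+\cE$ whenever $F\sd E'\Subset B_R(y)$. Then for $s<R$,
\[
I(B_s(y))\le C\big((R-s)^{-2}D(B_R(y))+\cE+G(B_R(y))\big).
\]
\end{enumerate}
\end{Prop}

The proof is in Appendix \ref{app:noncon}. From now on, admissible means $(\delta_0,r_0)$-admissible.

\begin{Lem}\label{lem:blowup}
Consider a sequence of pairs, points $y_i\in B_{r_0}(p_i)$ and scales $r_i\to0$. Suppose that $(E_i)_{y_i,r_i}$ and $(E_i')_{y_i,r_i}$ converge to sets that agree in $B_R$, where $R\in(0,\infty]$. Let $\Sigma_\infty$ be the boundary of the first limit. Suppose that $\lambda_i>0$ satisfy
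\[
\limsup_i\ \lambda_i^{-2}r_i^{-n}\big(I+G+r_i^{-2}D\big)(B_{sr_i}(y_i))<\infty\qquad\text{for all }s<R .
\]
Let $v_i$ be the height of the rescaled $\partial E_i'$ over the rescaled $\partial E_i$. Then along a subsequence $v_i/\lambda_i\to u$ in $C^1_{\rm loc}(\reg\Sigma_\infty\cap B_R)$, and for $s<R$,
\begin{align}
\tfrac12\int_{\Sigma_\infty\cap B_s}u^2&=\lim_i\lambda_i^{-2}r_i^{-n-2}D(B_{sr_i}(y_i)),\label{eq:Dlim}\\
\tfrac12\int_{\Sigma_\infty\cap B_s}\rho^{-2}u^2&\le\liminf_i\lambda_i^{-2}r_i^{-n}I(B_{sr_i}(y_i)).\label{eq:Ilim}
\end{align}
If in addition the rescalings of $\lambda_i^{-1}\log(w_i'/w_i)$ converge to $h$ in $C^1_{\rm loc}(B_R)$, then $u$ has locally finite energy and $(\Delta+|A|^2)u=\partial_\nu h$.
\end{Lem}

\begin{proof}
On compact subsets of $\reg\Sigma_\infty\cap B_R$ we have $v_i\to0$ in $C^3$, by (F1). There $v_i$ solves a linear elliptic equation whose coefficients converge to those of the Jacobi operator. Its right side is the normal derivative of the rescaled $\log(w_i'/w_i)$. This right side is $O(\lambda_i)$ in $L^\infty$ by the bound on $G$, and $v_i$ is $O(\lambda_i)$ in $L^2$ by the bound on $D$. Interior estimates give the convergence and the limit equation.

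Fix $t>0$. In $\{\rho\ge tr_i\}$ the set $E_i\sd E_i'$ is, for large $i$, the region between the two graphs. So \eqref{eq:Dlim} and \eqref{eq:Ilim} hold with all integrals restricted to that region. The set $\{\rho<tr_i\}$ contributes at most $t^2r_i^2I$ to $D$. Letting $t\to0$ gives both formulas.

Finally, test the limit equation with $\eta^2u$, where $\eta$ is an ambient cutoff times a cutoff in $\rho/t$. Together with \eqref{eq:Ilim}, this bounds $\int|\nabla u|^2$ locally.
\end{proof}

\subsection{Decay order monotonicity}
For a pair put $\cD(r)=r^{-n}D(B_r(p))$. Since $d\le\dist(\cdot,p)$, we always have
\begin{equation}\label{eq:trivial}
\cD(r)\le Cr^2 .
\end{equation}

\begin{Lem}\label{lem:three}
Let $\cK\subset\cS_\Lambda$ be a compact $O(n+1)$-invariant set of nonflat cones. Let $\beta\in(0,1)$ satisfy $\beta\notin\Gamma(\cC)$ for all $\cC\in\cK$. There is $\delta(\cK)>0$, depending also on $\beta$, with the following property. Consider a pair and a scale $r\le\min\{\delta(\cK),r_0\}$ such that:
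\begin{enumerate}
\item $w'=w$ on $B_{2r}(p)$;
\item $\bd(E_{p,r},\cK)\le\delta(\cK)$ and $\bd(E'_{p,r},\cK)\le\delta(\cK)$;
\item $\cD(r/2)\ge4^{-\beta}\cD(r)>0$.
\end{enumerate}
Then $\cD(r/4)\ge4^{-\beta}\cD(r/2)$.
\end{Lem}

\begin{proof}
Take a sequence of counterexamples with $\delta\to0$. The two rescaled sets subconverge to cones in $\cK$. If these cones differ, then $r^{-2}\cD(tr)\to c\,t^2$ with $c>0$. This contradicts (3), since $4^{-\beta}>\frac14$. So both limits are the same cone $\cC$.

Apply Proposition \ref{prop:noncon} in $B_r(p)$ with $\cE=G=0$. Then apply Lemma \ref{lem:blowup} with $R=1$ and $\lambda^2=r^{-2}\cD(r)$. We obtain a Jacobi field $u$ of locally finite energy on $\cC\cap B_1$ with
\[
\|u\|_t^2=2\lim\cD(tr)/\cD(r)\quad\text{for }t<1,\qquad\|u\|_1^2\le2 .
\]
Put $\tau=4^{-\beta}$. Then $u\ne0$, $\|u\|_{1/2}^2\ge\tau\|u\|_1^2$ and $\|u\|_{1/4}^2\le\tau\|u\|_{1/2}^2$. By \eqref{eq:norm},
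\[
\sum_jb_j(4^{-\gamma_j}-\tau)^2=\|u\|_{1/4}^2-2\tau\|u\|_{1/2}^2+\tau^2\|u\|_1^2\le0 .
\]
Since $\beta\notin\Gamma(\cC)$, all $b_j$ vanish. This is a contradiction.
\end{proof}

\section{Quadratic growth for almost every weight}\label{sec:growth}

A Borel subset of a separable Banach space is \textbf{Haar null} if some Borel probability measure vanishes on all of its translates. A countable union of Haar null sets is Haar null, and a Haar null set has empty interior \cite{Chr,HSY}. In this section we fix an integer $q\ge4$.

\subsection{Growth in a weak norm}
The following lemma is a one-variable form of Alexandrov's theorem on concave functions.

\begin{Lem}\label{lem:growth}
There are an integer $q'$ and closed sets $Q_M\subset W_\Lambda\cap C^q(N)$, $M\in\mathbb N$, such that:
\begin{enumerate}[(i)]
\item $(W_\Lambda\cap C^q)\setminus\bigcup_MQ_M$ is Haar null in $C^q(N)$;
\item if $w\in Q_M$, $T$ is a $w$-minimizer, and $T'\in\cT$ has $\cE:=A_w(T')-A_w(T)\le1$, then
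\begin{equation}\label{eq:weak}
|A_\phi(T')-A_\phi(T)|\le C_M\|\phi\|_{C^{q'}}\,\cE^{1/2}\qquad\text{for all }\phi\in C^\infty(N).
\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathfrak a(w)=\min_\cT A_w$. This function is concave. It is Lipschitz for the sup norm on $\{\frac1{2\Lambda}\le w\le2\Lambda\}$, because minimizers have bounded mass there.

Let $\phi_j$ be an orthogonal basis of eigenfunctions of the Laplacian of $N$, normalized by $\sup|\phi_j|=1$. By Weyl's law and elliptic estimates, there are $b,c>0$ such that $t_j=cj^{-b}$ satisfies $\sum t_j\|\phi_j\|_{C^q}\le\frac1{8\Lambda}$. Let $Q_M$ be the set of $w\in W_\Lambda\cap C^q$ with
\begin{equation}\label{eq:QM}
2\mathfrak a(w)-\mathfrak a(w+t\phi_j)-\mathfrak a(w-t\phi_j)\le Mj^{b+2}t^2\qquad\text{for all }j\ge1,\ |t|\le\tfrac1{4\Lambda}.
\end{equation}

(i) Fix $v\in C^q$ and let $w=v+\sum s_j\phi_j$, with the $s_j$ independent and uniform in $[-t_j,t_j]$. We may assume that some such $w$ lies in $W_\Lambda$. Then all weights appearing in \eqref{eq:QM} take values in $[\frac1{2\Lambda},2\Lambda]$.

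Freeze all variables but $s_j$. Then $\mathfrak a$ is a concave Lipschitz function of $s_j$, so $-\mathfrak a''$ is a positive measure of mass at most $C$. The left side of \eqref{eq:QM} is at most $2t^2$ times the maximal function of this measure at $s_j$. By the Hardy--Littlewood inequality, \eqref{eq:QM} fails for the index $j$ with probability at most $C/(Mj^{b+2}t_j)=C/(cMj^2)$. Summing over $j$ and letting $M\to\infty$ proves (i).

(ii) We have $\mathfrak a(w+t\phi_j)\le A_w(T')+tA_{\phi_j}(T')$ and $\mathfrak a(w-t\phi_j)\le A_w(T)-tA_{\phi_j}(T)$. Add these and use \eqref{eq:QM} with both signs of $t$:
\[
|A_{\phi_j}(T')-A_{\phi_j}(T)|\le\cE/t+Mj^{b+2}t\qquad\text{for }0<t\le\tfrac1{4\Lambda}.
\]
Take $t=\cE^{1/2}/(4\Lambda)$, or let $t\to0$ if $\cE=0$. Finally, for large $q'$, the coefficients of $\phi=\sum c_j\phi_j$ satisfy $\sum|c_j|j^{b+2}\le C\|\phi\|_{C^{q'}}$.
\end{proof}

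\subsection{Growth near a strict point}

\begin{Prop}\label{prop:coercive}
Given $M$ and $r_0$, there are $\eta,C>0$ with the following property. Consider a pair with $w\in Q_M$. Suppose that a $w$-minimizer $T$ and a current $T'\in\cT$ are equal to $m\,\partial[\![E]\!]$ and $m\,\partial[\![E']\!]$ in $B_{1/(2\Lambda)}(p)$, for the same $m\ge1$. If
\[
\cE:=A_w(T')-A_w(T)\le1\qquad\text{and}\qquad|(E\sd E')\cap B_{r_0}(p)|\le\eta,
\]
then $I(B_{r_0/8}(p))\le C\big(\cE+G(B_{r_0}(p))\big)$.
\end{Prop}

\begin{proof}
Replacing $E'$ by a local competitor $F$ turns $T'$ into another element of $\cT$, which has $A_w\ge A_w(T)$. So Proposition \ref{prop:noncon}(ii) applies with this $\cE$ in every ball contained in $B_{r_0}(p)$.

Write $Z=\cE+G(B_{r_0}(p))$. Suppose there is a sequence of counterexamples with $\eta\to0$ and $C\to\infty$. We omit its index. By Proposition \ref{prop:noncon}, $D(B_{r_0/4}(p))$ is positive and $Z=o(D(B_{r_0/4}(p)))$.

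\emph{Step 1: choosing a ball.} Put $b'=2(n+q')$. Let $r_*\to0$ so slowly that $\eta=o(r_*^{n+1})$ and $Z=o(r_*^{b'+n+1}D(B_{r_0/4}(p)))$. Choose $B_r(y)$ attaining at least half of
\[
\sup\big\{r^{b'}D(B_r(y)):r\le r_*,\ B_{8r}(y)\subset B_{r_0/2}(p)\big\}.
\]
Covering $B_{r_0/4}(p)$ by balls of radius $r_*$, and $B_{4r}(y)$ by balls of radius $r/2$, gives
\begin{equation}\label{eq:pick}
Z=o\big(r^{b'}D(B_r(y))\big),\qquad D(B_{4r}(y))\le C\,D(B_r(y)).
\end{equation}
In particular $\cE=o(r^{b'})$.

\emph{Step 2: the limits of $E_{y,r}$ and $E'_{y,r}$ agree in $B_4$.} Let $V(t)=t^{-n-1}|(E\sd E')\cap B_t(y)|$, so that $V(4r_*)\to0$. If the claim fails, then $V(4r)\ge\eps$ along a subsequence, for some $\eps\in(0,|B_1|)$. By continuity, $V(t)=\eps$ for some $t\in[4r,4r_*]$.

Apply \eqref{eq:weak} to test functions at scale $t$ around $y$. Since $\cE^{1/2}=o(t^{n+q'})$, the limits of $E_{y,t}$ and $E'_{y,t}$ have the same perimeter measure. Their reduced boundaries then agree up to an $\cH^n$-null set, so their symmetric difference has no perimeter. But it has volume $\eps$ in $B_1$, which is impossible.

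\emph{Step 3: blowing up.} By \eqref{eq:pick} and Proposition \ref{prop:noncon}, Lemma \ref{lem:blowup} applies with $R=2$ and $\lambda^2=r^{-n-2}D(B_r(y))$. By \eqref{eq:Dlim} the limit $u$ is nonzero. Choose a smooth $\phi_0$, supported near a regular point of $\Sigma_\infty$, with $\int u\,\partial_\nu\phi_0\ne0$. Let $\phi=\phi_0(r^{-1}\exp_y^{-1})$. The mean curvature of the rescaled $\partial E$ tends to $0$, so
\[
r^{-n}\big(A_\phi(T')-A_\phi(T)\big)=m\lambda\Big(\int u\,\partial_\nu\phi_0+o(1)\Big).
\]
Now \eqref{eq:weak} gives $\lambda^2\le Cr^{-b'}\cE$. Hence $r^{b'}D(B_r(y))\le C\cE$, contradicting \eqref{eq:pick}.
\end{proof}

\section{Proof of Theorem \ref{thm:tech}}

\subsection{Setup}
Fix $\Lambda$. Consider all compact $O(n+1)$-invariant sets $\cK\subset\cS_\Lambda$ of nonflat cones for which some $\beta\in(0,\frac1{n+2})$ lies outside $\bigcup_{\cC\in\cK}\Gamma(\cC)$. For each, fix such a $\beta$, and let $\delta(\cK)$ be given by Lemma \ref{lem:three}. These sets form a separable space in the Hausdorff metric. So we can select countably many of them such that every set of this kind lies in the open $\frac14\delta(\cK)$-neighborhood of a selected $\cK$.

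For a selected $\cK$ and $r_0\le\delta_0$ with $1/r_0\in\mathbb N$, let $\frM=\frM(\Lambda,\cK,r_0)$ be the set of quadruples $(w,m,E,p)$ such that:
\begin{enumerate}
\item $(w,E,p)$ is $(\delta_0,r_0)$-admissible;
\item $B_{1/\Lambda}(p)$ misses $\spt\partial T_0$, and some $w$-minimizer equals $m\,\partial[\![E]\!]$ in this ball, with $m\ge1$;
\item $\bd(E_{p,r},\cK)\le\frac12\delta(\cK)$ for all $r\le r_0$.
\end{enumerate}
Let $\pi(w,m,E,p)=w$.

Suppose that a smooth $w$ violates the conclusion of Theorem \ref{thm:tech} at a point $p$. The tangent cones at $p$, with their rotations, form a compact set of the kind above when $\Lambda$ is large. Hence $w\in\pi(\frM)$ for one of these countably many sets $\frM$. It therefore suffices to show that each $\pi(\frM)\cap C^\infty$ is closed and nowhere dense in $C^\infty(N)$.

Fix $\frM$ and $q\ge4$, and consider only weights in $C^q$. Give $\frM$ the separable metric
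\[
\|w-w'\|_{C^q}+|m-m'|+|E\sd E'|+\dist(p,p').
\]
If the weights of a sequence in $\frM$ converge in $C^q$, then a subsequence converges in $\frM$. Indeed, the minimizers have bounded mass, so $m$ is bounded by the density estimates. The compactness theorem applies, and conditions (1)--(3) pass to the limit. Thus $\pi$ maps closed sets to closed sets. Put $\frM_M=\frM\cap\pi^{-1}(Q_M)$.

\subsection{The singular point determines the parameter}

\begin{Prop}\label{prop:holder}
Every point of $\frM_M$ has a closed neighborhood $\cU\subset\frM_M$ with the following property. There are linearly independent $h_1,\dots,h_{n+2}\in C^\infty(N)$ and a constant $C$ such that, if $(w,m,E,p)$ and $(w',m',E',p')$ lie in $\cU$ and $w'-w=\sum\sigma_lh_l$, then
\[
|\sigma|\le C\dist(p,p')^{1-\beta}.
\]
\end{Prop}

\begin{proof}
Let $(w_0,m,E_0,p_0)$ be the given point. Choose $r_i\to0$ such that $(E_0)_{p_0,r_i}$ converges to a cone with boundary $\cC$. By Proposition \ref{prop:noncon}(i), $\cC$ satisfies \eqref{eq:hardy}. Take $H_l$ from Lemma \ref{lem:excite} and put $h^i_\sigma=H_\sigma(r_i^{-1}\exp_{p_0}^{-1})$.

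An \emph{$i$-pair} will mean two elements of a closed neighborhood $\cU_i$ with $w'-w=h^i_\sigma$ and $\sigma\ne0$. We take $\cU_i$ so small that the multiplicity is constant on it and Proposition \ref{prop:coercive} applies to all $i$-pairs. We also arrange the following, uniformly over $i$-pairs as $i\to\infty$: we have $\sigma\to0$ and $w\to w_0$, both marked points are within $o(r_i)$ of $p_0$, and both sets, rescaled at $(p_0,r_i)$, converge to the cone.

\emph{Step 1: an energy bound.} Constants in this step do not depend on $i$, which we take large. Let $T,T'$ be the minimizers of an $i$-pair. Since $A_{w'}(T')\le A_{w'}(T)$,
\[
0\le\cE=A_w(T')-A_w(T)\le A_{h^i_\sigma}(T)-A_{h^i_\sigma}(T').
\]
Near the support of $H_\sigma$, the rescaled $\partial E'$ is the graph of a function $v$ over the rescaled $\partial E$. Hence $\cE\le Cr_i^n|\sigma|\,\|v\|_{C^1}$.

Write $I=I(B_{r_0/8}(p))$ and $G=G(B_{r_0}(p))$. The integrand of $G$ vanishes outside $B_{6r_i}(p)$, so $G\le Cr_i^n|\sigma|^2$. Interior estimates give $\|v\|_{C^1}^2\le Cr_i^{-n}I+C|\sigma|^2$. Inserting these bounds in Proposition \ref{prop:coercive} yields
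\[
I\le Cr_i^n|\sigma|\,(r_i^{-n}I+|\sigma|^2)^{1/2},\qquad\text{and so}\qquad I\le C_0r_i^n|\sigma|^2 .
\]

\emph{Step 2: the initial scale.} Take any sequence of $i$-pairs with $i\to\infty$. Since $\rho\le\dist(\cdot,p)$, Step 1 allows us to apply Lemma \ref{lem:blowup} at $(p,r_i)$ with $R=\infty$ and $\lambda=|\sigma|$. A subsequence gives $u$ on $\cC$ with
\[
Ju=w_0(p_0)^{-1}\partial_\nu H_{\hat\sigma},\qquad|\hat\sigma|=1,\qquad\int_\cC\rho^{-2}u^2\le2C_0 .
\]
Lemma \ref{lem:excite} provides $s$ and $a$ that do not depend on the sequence. By \eqref{eq:Dlim}, for all large $i$, every $i$-pair satisfies
\begin{equation}\label{eq:start}
\cD(sr_i)\ge\tfrac12a\,r_i^2|\sigma|^2,\qquad\cD(sr_i/2)\ge4^{-\beta}\cD(sr_i).
\end{equation}

\emph{Step 3: iteration.} By (F1) and condition (3) for $E'$, there is $\theta>0$ such that $\bd(E'_{p,r},\cK)\le\delta(\cK)$ whenever $r\le\min\{\theta,r_0\}$ and $\dist(p,p')\le\theta r$. Fix $i$ so large that \eqref{eq:start} holds and $r_i\le\min\{\theta,r_0,\delta(\cK)\}$. Put $\cU=\cU_i$ and $h_l=H_l(r_i^{-1}\exp_{p_0}^{-1})$.

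Let $t_j=2^{-j}sr_i$. We have $w'=w$ on $B_{2t_0}(p)$. Starting from \eqref{eq:start}, Lemma \ref{lem:three} applies successively at the scales $t_0,t_1,\dots$, as long as $\theta t_j\ge\dist(p,p')$. For all such $j$, using \eqref{eq:trivial},
\[
\tfrac12a\,r_i^2|\sigma|^2\,(t_j/t_0)^{2\beta}\le\cD(t_j)\le Ct_j^2 .
\]
So $|\sigma|\le Ct_j^{1-\beta}$, where $C$ now depends on $i$. Taking $j$ as large as possible proves the claim. If no $j$ qualifies, then $\dist(p,p')>\theta t_0$, and the claim holds because $\sigma$ is bounded.
\end{proof}

\subsection{Conclusion}
Let $\cU$ be as in Proposition \ref{prop:holder}, and fix $v\in C^q$. For each $\sigma$ with $v+\sum\sigma_lh_l\in\pi(\cU)$, choose a corresponding marked point $p(\sigma)$. Then
\[
|\sigma-\sigma'|\le C\dist(p(\sigma),p(\sigma'))^{1-\beta}.
\]
So these $\sigma$ form the image of a subset of $N$ under a $(1-\beta)$-H\"older map. The image has Hausdorff dimension at most $\frac{n+1}{1-\beta}<n+2$, hence Lebesgue measure zero in $\RR^{n+2}$. Thus the closed set $\pi(\cU)$ is Haar null.

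Countably many such $\cU$ cover each $\frM_M$. Together with Lemma \ref{lem:growth}(i), this shows that $\pi(\frM)$ is Haar null in $C^q$. It is also closed, so its complement is open and dense in $C^q$. Smooth functions are dense in $C^q$, and $q\ge4$ was arbitrary. Therefore $\pi(\frM)\cap C^\infty$ is closed and nowhere dense in $C^\infty(N)$. This proves Theorem \ref{thm:tech}. \qed

\section{Proof of Theorem \ref{thm:main} and its corollaries}

Take the residual set of Theorem \ref{thm:tech}. If the tangent cone $\cC$ at a strict point is unique up to rotation, then the union in that theorem is the discrete set $\Gamma(\cC)$. It cannot contain an interval. This proves Theorem \ref{thm:main}.

A point as in Corollary \ref{cor:necks} is strict by Proposition \ref{prop:leaves}. The leaves other than $\cC_\circ$ are smooth, so every tangent cone at that point is a rotation of $\cC_\circ\times\RR^k$. Theorem \ref{thm:main} excludes such a point.

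In Corollary \ref{cor:reduction}, let $p$ be a singular point of density at most $\Theta$. By the monotonicity formula, every singularity model at $p$ has density at most $\Theta$ at infinity. So $p$ is strict by (1). By (2), the union in Theorem \ref{thm:tech} is countable, which is a contradiction. \qed

\appendix

\section{The non-concentration estimate}\label{app:noncon}

We prove Proposition \ref{prop:noncon}. Let $(w,E,p)$ be $(\delta,r_0)$-admissible. We work near $p$, where $\rho\le\dist(\cdot,p)$ is small.

\subsection{The excess measure}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\kappa]$ and to $0$ on $[2\kappa,\infty)$. Put $X=\chi(d/\rho)\nabla\bar d$. Then $|X|\le1$, $X=\nu$ on $\reg\Sigma$, and $X$ is locally Lipschitz off $\sing\Sigma$. Stationarity gives $\Div(wX)=0$ on $\reg\Sigma$. The Riccati equation for $\nabla^2\bar d$ and (F2) then give
\[
|\Div(wX)|\le Cd/\rho^2 .
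\]
For a set $F$ of finite perimeter define the measures
\begin{align*}
\mu_F(U)&=\int_{\partial^*F\cap U}w\,(1-\langle X,\nu_F\rangle)+\int_U(\mathbf 1_F-\mathbf 1_E)\Div(wX),\\
e_F(U)&=\int_{\partial^*F\cap U}(1-\langle X,\nu_F\rangle)+\int_{U\cap(F\sd E)}d/\rho^2 .
\end{align*}
They are finite by (F3), give no mass to $\sing\Sigma$, and vanish for $F=E$. Also $|\mu_F|\le Ce_F$. If $F\sd F'\Subset U$, the divergence theorem gives
\begin{equation}\label{eq:mu}
P_w(F)-P_w(F')=\mu_F(U)-\mu_{F'}(U).
\end{equation}
Here $\sing\Sigma$ is cut off using (F3).

\subsection{Strictness at the regularity scale}
For $y\notin\sing\Sigma$ and $R>1$ let
\[
\Omega(y,R)=\{x:\dist(x,y)\le R\rho(y),\ \rho(x)\ge\rho(y)/R\}.
\]

\begin{Lem}\label{lem:local}
There is $c_1=c_1(\Lambda)>0$ such that for every $R$ the following holds if $\delta$ is small in terms of $R$. For $y\in B_{r_0}(p)\setminus\sing\Sigma$ and $F\sd E\subset\Omega(y,R)$,
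\[
P_w(F)-P_w(E)\ge c_1\int_{F\sd E}d/\rho^2 .
\]
The same holds, with $w=1$, for every tangent cone of $E$ at $p$ and every $y$ outside its singular set.
\end{Lem}

\begin{proof}
All rescalings of a tangent cone are within $\delta$ of $\cS_\Lambda$, so one argument covers both statements. Take a sequence with $\delta_i\to0$. Rescale about $y_i$ by $\rho(y_i)$ and divide the weight by $w_i(y_i)$. The sets $E_i$ subconverge to some $E_\infty\in\cS_\Lambda$ with $\rho(0)=1$. The regions $\Omega(y_i,R)$ lie in a fixed compact subset of an open set $U\Subset\RR^{n+1}\setminus\sing\Sigma_\infty$. By (F1) there are embeddings $\Phi_i:U\to\RR^{n+1}$, tending to the identity in $C^4$, that carry $E_\infty$ to $E_i$.

Pull everything back by $\Phi_i$, and let $d,\rho,X,e$ now refer to $E_\infty$. The functional becomes $\int_{\partial^*F}(1+b_i(x,\nu_F))$, where $b_i$ is $1$-homogeneous in $\nu$ and $b_i\to0$ in $C^3(U\times\mathbb S^n)$. Put $Y_i=\chi(d/\rho)\,\partial_\nu b_i(x,\nabla\bar d)$. By Taylor's theorem and homogeneity,
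\[
|b_i(x,\nu)-\langle Y_i,\nu\rangle|\le o(1)\,(1-\langle X,\nu\rangle)\qquad\text{for }|\nu|=1 .
\]
The hypersurface $\Sigma_\infty$ is stationary both for area and for the pulled-back functional. So $\Div Y_i=0$ on $\Sigma_\infty$, and hence $|\Div Y_i|\le o(1)\,d/\rho^2$ in $U$. By the divergence theorem, the pulled-back deficit of $F$ differs from $P(F)-P(E_\infty)$ by at most $o(1)\,e_F(U)$.

Combining \eqref{eq:strict} and \eqref{eq:mu} gives $P(F)-P(E_\infty)\ge c\,e_F(U)$. So for large $i$ the error is absorbed, and the pulled-back deficit is at least $\frac1{2\Lambda}\int_{F\sd E_\infty}d/\rho^2$. Finally, for large $i$ we have $d_i\circ\Phi_i\le2d$ and $\rho_i\circ\Phi_i\ge\rho/2$ on the relevant compact set. This gives the claim with $c_1$ independent of $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noncon}(i)]
We use the IMS localization formula. Choose $f\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}f(t-j)^2=1$. For $j\in\mathbb Z$, $z\in\mathbb Z^{n+1}$ and a large $L$, put on the tangent cone
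\[
\chi_{j,z}=f(L^{-1}\log\rho-j)\prod_{l=1}^{n+1}f\big(L^{-1}e^{-L(j+1)}x_l-z_l\big).
\]
Then $\sum\chi_{j,z}^2=1$ and $\sum|\nabla\chi_{j,z}|^2\le CL^{-2}\rho^{-2}$. Each $\chi_{j,z}$ is supported in some $\Omega(y,R)$ with $R=R(L)$. By Lemma \ref{lem:local}, applied with $2R$ to small graphs, each $\chi_{j,z}u$ satisfies \eqref{eq:hardy} with constant $c_1$. Summing gives \eqref{eq:hardy} for $u$ with constant $c_1-CL^{-2}$. We fix $L$ so that this is positive, and then choose $\delta_0$.
\end{proof}

\subsection{Cutting and pasting}
Consider a pair and a length $\ell>0$. Cover the complement of $\sing\Sigma$ by Whitney balls $B^i=B_{r_i}(x_i)$, where $r_i=\frac\kappa{100}\min\{\rho(x_i),\ell\}$. We choose them locally finite off $\sing\Sigma$, with the balls $5B^i$ having bounded overlap. Put
\[
\eps_i=r_i^{-2}D(5B^i)+G(B^i).
\]

\begin{Lem}\label{lem:lens}
We have $e_{E'}(\overline{2B^i})\le C\eps_i$. There are sets $K_i^-\subset E\subset K_i^+$, equal to $E$ outside a compact subset of $2B^i$, such that $K_i^-\subset E'\subset K_i^+$ in $B^i$ and $e_{K_i^\pm}(2B^i)\le C\eps_i$.
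\end{Lem}

\begin{proof}
Let $h$ be the essential supremum of $d$ on $(E\sd E')\cap3B^i$, and let $\eps_0$ be a small constant.

Suppose $h\ge\eps_0r_i$. The volume density estimate for $E'$, at a point where $d\ge h/2$, gives $\eps_i\ge cr_i^n$. Take $K_i^+=E\cup\frac32B^i$ and $K_i^-=E\setminus\frac32B^i$. All the energies in the statement are $O(r_i^n)$.

Suppose $h<\eps_0r_i$. By (F2) and the $\eps$-regularity theorem, $\partial E'\cap\frac52B^i$ is the graph of a small function $v$ over $\Sigma$. It solves a linear elliptic equation with right side $O(|\nabla\log(w'/w)|)$. Let $h'$ be the supremum of $|v|+r_i|\nabla v|$ over $\frac94B^i$. Interior estimates give $h'^2r_i^{n-2}\le C\eps_i$, and $h'/r_i$ is small. Let $\zeta$ be a cutoff supported in $2B^i$ with $\zeta=1$ on $B^i$, and take $K_i^\pm=\{\bar d<\pm h'\zeta\}$. All the energies in the statement are $O(h'^2r_i^{n-2})$.
\end{proof}

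For a Borel set $A$, let $\mathcal J(A)$ be the set of $i$ such that $\overline{2B^i}$ meets both $A$ and its complement. Put $K^+=E\cup\bigcup_{\mathcal J(A)}K_i^+$ and $K^-=E\cap\bigcap_{\mathcal J(A)}K_i^-$. Define
\[
F_A=\begin{cases}E'&\text{in }A,\\ (E'\cap K^+)\cup K^-&\text{outside }A.\end{cases}
\]
The two formulas agree in each $B^i$ with $i\in\mathcal J(A)$. So $F_A=E'$ in a neighborhood of $\bar A\setminus\sing\Sigma$. Also $F_A=E$ outside $A\cup\bigcup_{\mathcal J(A)}2B^i$.

The set $F_A$ has finite perimeter, because $\sum r_i^n<\infty$ locally by (F3) and $\sing\Sigma$ is closed and $\cH^n$-null. The reduced boundary of a union or an intersection is contained in the union of the reduced boundaries, with the same normals, up to a null set. Also $F_A\sd E\subset E'\sd E$. Hence Lemma \ref{lem:lens} gives
\begin{equation}\label{eq:cut}
\mu_{F_A}=\mu_{E'}\ \text{ on }A,\qquad|\mu_{F_A}|(A^c)\le C\sum_{i\in\mathcal J(A)}\eps_i .
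\end{equation}

\subsection{Proof of Proposition \ref{prop:noncon}(ii)}
Write $B_t=B_t(y)$. Take $s,\ell$ with $s+2\ell\le R$, and a large constant $L$. We make three independent random choices.
\begin{itemize}
\item Choose a radius $t$ uniformly in $(s,s+\ell)$.
\item Choose $\xi$ uniformly in $(0,L)$. Divide the complement of $\sing\Sigma$ into the layers $\{e^{\xi+jL}\le\rho<e^{\xi+(j+1)L}\}$, $j\in\mathbb Z$.
\item Divide the $j$-th layer by a uniformly translated grid of cubes of side $Le^{\xi+(j+1)L}$, in normal coordinates at $p$.
\end{itemize}
Let $A_1,A_2,\dots$ be the nonempty intersections of the resulting cells with $B_t$. Let $\mathcal J$ be the union of all $\mathcal J(A_l)$ and of $\mathcal J(B_t^c)$. Each $i$ belongs to a bounded number of these sets. The probability that $i\in\mathcal J$ is at most $C(L^{-1}+r_i/\ell)$. If $i\in\mathcal J$, then $5B^i\subset B_{s+2\ell}$.

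Each $F_{A_l}\sd E$ lies in some $\Omega(y',R')$, with $y'\in A_l$ and $R'=R'(L)$. If $\delta$ is small in terms of $L$, then Lemma \ref{lem:local}, \eqref{eq:mu} and \eqref{eq:cut} give
\[
c_1I(A_l)\le\mu_{E'}(A_l)+C\sum_{\mathcal J(A_l)}\eps_i .
\]
Next compare $E'$ with $F_{B_t^c}$. The hypothesis on $\cE$, with \eqref{eq:mu} and \eqref{eq:cut}, gives
\[
\mu_{E'}(B_t)\le\cE+C\sum_{\mathcal J(B_t^c)}\eps_i .
\]
Summing over $l$ yields $c_1I(B_s)\le\cE+C\sum_{\mathcal J}\eps_i$.

Now take expectations. With $\varrho=\min\{\rho,\ell\}$ we have
\[
(L^{-1}+\varrho/\ell)\,\varrho^{-2}\le2L^{-1}\rho^{-2}+(L+2)\ell^{-2}.
\]
Therefore, with $C$ independent of $L$,
\[
I(B_s)\le\frac CL\,I(B_{s+2\ell})+CL\,\ell^{-2}D(B_R)+C\big(\cE+G(B_R)\big).
\]
Fix $L\ge2C$, and then $\delta_0$. Since $I(B_R)<\infty$, the standard iteration lemma \cite[Lemma 6.1]{Giu} absorbs the first term on the right. This completes the proof. \qed

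\section{Strictness of Hardt--Simon leaves}\label{app:leaves}

Let $\cC_\circ\subset\RR^{m+1}$ be a regular, strictly stable, strictly minimizing hypercone, and let $-\alpha=\gamma_1$. Strict stability means that $m-\alpha>2+\alpha$.

We use the following facts from \cite{HS}, as recalled in \cite[Appendix H]{CMSW}. There is a function $\frT\in C^1(\RR^{m+1}\setminus\{0\})$, homogeneous of degree $1+\alpha$, whose level sets $S_\lambda$ are minimizing, with $S_0=\cC_\circ$. The leaves $S_{\pm1}$ are smooth, connected and star-shaped. At infinity they are graphs of $\pm r^{-\alpha}\psi_1+O(r^{-\alpha-\eps})$, with the corresponding bounds on two derivatives. It follows that $|\nabla\frT|$ is comparable to $|x|^\alpha$. The field $X_0=\nabla\frT/|\nabla\frT|$ is continuous and divergence-free away from $0$.

\begin{Prop}\label{prop:leaves}
There is $c>0$ such that $\{\frT<\lambda\}\times\RR^k$ is $c$-strict for all $\lambda\in\RR$ and $k\ge0$.
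\end{Prop}

The case $\lambda=0$ is in \cite{Niu}. The proof below adapts the subcalibration method of \cite{DPM,Niu} to the other leaves.

\begin{proof}
Put $t=|\lambda|^{1/(1+\alpha)}$, and let $d,\rho$ refer to $S_\lambda$. We write $\simeq$ for comparability with constants independent of $\lambda$. Then
\begin{equation}\label{eq:compare}
\rho\simeq|x|+t,\qquad|\frT-\lambda|\simeq d\,\rho^\alpha .
\end{equation}
The first follows from the asymptotics. The second follows from $|\nabla\frT|\simeq|x|^\alpha$ when $|x|\ge t$, and from scaling and compactness when $|x|\le t$.

\emph{Step 1: a field tangent to the leaves.} Let $\varphi=1/|\nabla\frT|$. A field $Z$ tangent to the leaves has $\Div Z=\varphi^{-1}\Div_{S}(\varphi Z)$ on each leaf $S$. For the tangential part $x^\top$ of the position vector, this equals $m-\alpha+o(1)$ at infinity on $S_{\pm1}$.

The flux of $\varphi x^\top$ out of a large connected compact domain in $S_{\pm1}$ is positive. So we can choose a positive function $f$ on $S_{\pm1}$ that equals $\Div x^\top$ outside a compact set and has $\int\varphi(f-\Div x^\top)=0$. Solve the divergence equation with compact support, and extend by homogeneity of degree one. We obtain a field $Z$ tangent to the leaves, and constants $\theta,c_0>0$, such that
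\[
|Z|\le C|x|,\qquad c_0\le\Div Z\le C,
\]
\[
Z=x^\top\ \text{ and }\ \Div Z\ge2+\alpha+c_0\qquad\text{where }|\frT|\le\theta|x|^{1+\alpha}.
\]

\emph{Step 2: the subcalibration.} Put $R=\max\{|x|,(|\frT|/\theta)^{1/(1+\alpha)}\}$, so that $R\simeq|x|$. We have $\langle Z,\nabla R\rangle=0$ where $R>|x|$, and $\langle Z,\nabla R\rangle\le R$ almost everywhere else. Define
\[
Y=(\frT-\lambda)(R+t)^{-2-\alpha}Z,\qquad\Psi=K(\frT-\lambda)^2(|x|+t)^{-2-2\alpha}.
\]
By Step 1 and \eqref{eq:compare}, $\operatorname{sgn}(\frT-\lambda)\Div Y\simeq d/\rho^2$. For a large constant $K$ we also have $|Y|^2\le\Psi\le C$ and $|\nabla\Psi|\le Cd/\rho^2$.

For small $\eps>0$ let $X=(1-\eps^2\Psi)X_0+\eps Y$. Since $Y\perp X_0$, we have $|X|\le1$. Moreover $X=\nu$ on $S_\lambda$, and
\[
\operatorname{sgn}(\frT-\lambda)\Div X\ge(c\eps-C\eps^2)\,d/\rho^2 .
\]
The field $X$ is continuous away from $0$, so its divergence has no singular part on $\cC_\circ$. Extend $X$ trivially along $\RR^k$, and let $E=\{\frT<\lambda\}\times\RR^k$. For $E\sd F\Subset B_{R_0}$, the divergence theorem gives
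\[
P(F;B_{R_0})-P(E;B_{R_0})\ge\int(\mathbf 1_F-\mathbf 1_E)\Div X\ge c\int_{E\sd F}\frac d{\rho^2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{CMSW}
\bibitem[CLW]{CLW} A.~Carlotto, Y.~Li, Z.~Wang, \emph{Non-persistence of strongly isolated singularities, and geometric applications}, arXiv:2411.12677.
\bibitem[CN]{CN} J.~Cheeger, A.~Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).
\bibitem[CMS1]{CMS1} O.~Chodosh, C.~Mantoulidis, F.~Schulze, \emph{Generic regularity for minimizing hypersurfaces in dimensions 9 and 10}, arXiv preprint (2023).
\bibitem[CMS2]{CMS2} O.~Chodosh, C.~Mantoulidis, F.~Schulze, \emph{Improved generic regularity of codimension-1 minimizing integral currents}, Ars Inven. Anal. (2024), Paper No.~3.
\bibitem[CMSW]{CMSW} O.~Chodosh, C.~Mantoulidis, F.~Schulze, Z.~Wang, \emph{Generic regularity for minimizing hypersurfaces in dimension 11}, arXiv preprint (2025).
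\bibitem[Chr]{Chr} J.~P.~R.~Christensen, \emph{On sets of Haar measure zero in abelian Polish groups}, Israel J. Math. 13 (1972).
\bibitem[DPM]{DPM} G.~De Philippis, F.~Maggi, \emph{Sharp stability inequalities for the Plateau problem}, J. Differential Geom. 96 (2014).
\bibitem[Giu]{Giu} E.~Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.
\bibitem[HS]{HS} R.~Hardt, L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).
\bibitem[HSY]{HSY} B.~Hunt, T.~Sauer, J.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem[LW]{LW} Y.~Li, Z.~Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, arXiv:2205.01047.
\bibitem[Liu1]{Liu1} Z.~Liu, \emph{Area-minimizing submanifolds are not generically smooth, except for geodesics, minimal surfaces, and minimal hypersurfaces}, arXiv:2607.24735.
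\bibitem[Liu2]{Liu2} Z.~Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.
\bibitem[Mag]{Mag} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem[Niu]{Niu} G.~Niu, \emph{Strict stability and strict minimality of regular area-minimizing hypercones: a quantitative characterization}, arXiv:2608.27398.
\bibitem[Sim1]{SimGMT} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem[Sim2]{Sim83} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem[Sim3]{Sim87} L.~Simon, \emph{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. 26 (1987).
\bibitem[Sim4]{Sim94} L.~Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).
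\bibitem[Sim5]{Sim23} L.~Simon, \emph{Stable minimal hypersurfaces in $\RR^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\RR^\ell$}, Ann. of Math. 197 (2023).
\bibitem[Sims]{Simons} J.~Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968).
\bibitem[Sma]{Sma} N.~Smale, \emph{Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds}, Comm. Anal. Geom. 1 (1993).
\bibitem[Wan]{Wan} Z.~Wang, \emph{Deformations of singular minimal hypersurfaces I, isolated singularities}, arXiv:2011.00548.
\bibitem[Whi]{Whi} B.~White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991).
\bibitem[Yau]{Yau} S.-T.~Yau, \emph{Problem section}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, 1982.
\bibitem[Zhu]{Zhu} J.~Zhu, \emph{First stability eigenvalue of singular minimal hypersurfaces in spheres}, Calc. Var. Partial Differential Equations 57 (2018).
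\end{thebibliography}

\end{document}
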